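\documentclass[a4paper,11pt,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate,parskip}
\usepackage[top=2.5cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Pure phases of the classical XY and Heisenberg models at every temperature, with applications to long-range order}
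\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the nearest-neighbour spin O($N$) model on $\Z^d$ with $N\in\{2,3,4\}$ and prove that, at every temperature, its ergodic Gibbs measures form a single orbit of the rotation group. For $N=3$ and low temperature this is Problem 5B in the list of \textit{Simon (1984)}. For $N=2$ it removes the countable set of exceptional temperatures from the theorem of \textit{Fr\"ohlich and Pfister (1983)}. As applications, we show that the pressure is continuously differentiable in the temperature and that the measures on large tori converge. In dimension $d\geq3$ we also find the point-wise limit of the correlation between any two distant local observables on the torus. In particular, the spin-spin correlation tends to the square of the spontaneous magnetisation.
\end{abstract}

\section{Introduction}\label{sec:intro}

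We study the spin O($N$) model on $\Z^d$, in which every vertex carries a unit vector of $\R^N$ and neighbouring vectors tend to align. The cases $N=2$ and $N=3$ are the classical XY and Heisenberg models. A \emph{pure phase} is a Gibbs measure which is invariant and ergodic under translations. We prove that, for $N\in\{2,3,4\}$ and at every temperature, any two pure phases are rotations of one another. This answers two questions.

The first concerns the phase diagram. Fr\"ohlich, Simon and Spencer \cite{FSS} proved that the rotation symmetry is broken at low temperature if $d\geq3$, so that there is at least a sphere of pure phases. Simon \cite[Problem 5B]{Simon} asked for a proof that the low temperature Heisenberg model has no others. For the Ising model the analogous statement was obtained by Lebowitz \cite{Leb} outside a countable set of temperatures, and by Bodineau \cite{Bod} and Raoufi \cite{Rao} at all temperatures. For the XY model it is known when the magnetisation vanishes \cite{BFL} and when the pressure is differentiable in the temperature \cite{MMP,FP}, which again leaves a countable set of possible exceptions. These proofs use Ginibre's inequality \cite{Gin}, which is not available for three components. For the Heisenberg model, particular states have been studied in a non-zero field \cite{FR}, in the limit of a vanishing field \cite{Qiu}, and by low temperature expansions \cite{GO}. To our knowledge, its pure phases had not been classified at any temperature in the ordered regime.

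The second question concerns the torus. The method of \cite{FSS} bounds the Ces\`aro mean of the spin-spin correlation from below. Lees and Taggi \cite{LT1,LT2} derived site-monotonicity from reflection positivity and used it to turn such bounds into point-wise ones. One expects the correlation between distant vertices to converge to the square of the spontaneous magnetisation; the general argument of Griffiths \cite{Gri} gives only an inequality for the Ces\`aro mean. We prove this convergence, and we identify the limit for every pair of local observables.

One step of our proof resembles the mechanism of \cite[Lemma 4.1]{LT2}. There a set of vertices is folded along a reflection in the two possible ways, the two folded sets are shown to have on average at least the weight of the original one, and order relations between vertices follow. We fold a \emph{pair of configurations} along the reflection which exchanges the two copies, and we obtain an order relation between \emph{pure phases}. More precisely, we split each spin into two blocks with at most two components each, and we replace the two fields of lengths of the first block by their maximum and minimum. This shows that any two pure phases are stochastically ordered. The larger one is at least as magnetised in the first block, and at most as magnetised in the second. If both magnetisations are first rotated to a common direction which lies in neither block, their norms must therefore agree. On the torus we then use the spatial inequality of \cite{LT2} itself.

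Several ingredients come from earlier work. The splitting of the spin and its monotonicity properties go back to Dunlop \cite{Dun}, Kunz, Pfister and Vuillermot \cite{KPV}, and Campbell and Chayes \cite{CC}. Comparing two phases by exchanging parts of their configurations at no cost in free energy is an idea from Sheffield's work on random surfaces \cite{She}. Our way of coupling them is modelled on the transport proof of the four functions theorem in \cite{GRST}. Lemma \ref{lem:mmp} is the argument of \cite{Leb,MMP,FP}, written for inhomogeneous couplings, and Lemma \ref{lem:conditional} is in the spirit of the rounding effect of Aizenman and Wehr \cite{AW}.

\section{Model and main results}\label{sec:model}

Let $d\geq2$, $N\geq2$ and $\beta>0$. A configuration is a family $S=(S_x)_{x\in\Z^d}$ of points of the sphere $\Sph^{N-1}$, and all spheres carry their uniform probability measure. For a finite set $\Lambda\subset\Z^d$ and a configuration $\eta$, let $\mu^\eta_\Lambda$ be the probability measure under which $S=\eta$ outside $\Lambda$ and the spins in $\Lambda$ have density proportional to
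\[
\exp\Big(\beta\sum_{\{x,y\}\cap\Lambda\neq\emptyset}S_x\cdot S_y\Big),
\]
the sum being over nearest-neighbour edges. A probability measure is a \emph{Gibbs measure} if, for each finite $\Lambda$, its conditional law given that $S=\eta$ outside $\Lambda$ is $\mu_\Lambda^\eta$.

We write $T_x$ for the translation by $x$ and $\Gcal_\beta$ for the set of translation invariant Gibbs measures. The pure phases are the ergodic elements of $\Gcal_\beta$. They exist, and every element of $\Gcal_\beta$ is a mixture of them \cite[Chapter 14]{Geo}. The \emph{magnetisation} of $\nu\in\Gcal_\beta$ is $M(\nu)=\nu(S_0)\in\R^N$. If $\nu$ is a pure phase and $R\in O(N)$, then the image $R\nu$ of $\nu$ under the rotation of all spins is a pure phase with magnetisation $RM(\nu)$. We set $\Lambda_r=[-r,r]^d\cap\Z^d$, and $|\partial\Lambda|$ is the number of edges with exactly one end in $\Lambda$.

\subsection{The torus and reflection positivity}

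For even $L$, let $\la\cdot\ra_L$ be the expectation for the same model on $\T_L=\Z^d/L\Z^d$. Fix a coordinate $j$, and for $n\in\Z$ let $\vartheta_n$ be the reflection which replaces $x_j$ by $n-x_j$. The torus measure is reflection positive \cite{FILS}: if $A$ and $B$ are bounded real functions of the spins in the half $\{(n-L)/2\leq x_j\leq n/2\}$, then
\begin{equation}\label{eq:RP}
\la A\,\vartheta_nA\ra_L\geq0,\qquad \la A\,\vartheta_nB\ra_L^2\leq\la A\,\vartheta_nA\ra_L\,\la B\,\vartheta_nB\ra_L .
\end{equation}
We shall also use the infrared bound of \cite{FSS}. If $f:\T_L\to\R$ has zero sum and $\hat f(k)=\sum_xf_xe^{\mathrm ik\cdot x}$, then
\begin{equation}\label{eq:IR}
\Big\la\Big|\sum_xf_xS_x\Big|^2\Big\ra_L\leq\frac{N}{\beta L^d}\sum_{k\neq0}\frac{|\hat f(k)|^2}{\omega(k)},\qquad\omega(k)=2\sum_{j=1}^d(1-\cos k_j),
\end{equation}
where $k$ runs over the dual torus.

\subsection{Main results}

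Our first theorem describes all periodic Gibbs measures.

\begin{thm}\label{thm:phases}
Let $d\geq2$, $N\in\{2,3,4\}$ and $\beta>0$. There is a number $m^*=m^*(\beta)\geq0$ with the following properties.
\begin{enumerate}[(i)]
\item Every pure phase $\nu$ satisfies $|M(\nu)|=m^*$.
\item For each $v\in\Sph^{N-1}$ there is exactly one pure phase $\mu^v$ with $M(\mu^v)=m^*v$.
\item Each $\mu^v$ is mixing. Every Gibbs measure which is invariant under a subgroup of $\Z^d$ of finite index equals $\int\mu^v\,\pi(\mathrm dv)$ for some probability measure $\pi$ on $\Sph^{N-1}$.
\end{enumerate}
\end{thm}

By (ii) we have $R\mu^v=\mu^{Rv}$. Hence the pure phases form a single orbit of $SO(N)$, which is a sphere if $m^*>0$ and a point if $m^*=0$. The first case occurs for $d\geq3$ and large $\beta$ by \cite{FSS}, so Theorem \ref{thm:phases} solves Simon's problem.

Our second theorem says that, in dimension $d\geq3$, distant parts of a large torus are in the same pure phase, and that this phase is chosen uniformly at random.

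\begin{thm}\label{thm:torus}
Let $d\geq3$, $N\in\{2,3,4\}$ and $\beta>0$. The following hold as $L\to\infty$ through even integers.
\begin{enumerate}[(i)]
\item The average $L^{-d}\sum_{x\in\T_L}S_x$ converges in law to $m^*V$, where $V$ is uniform on $\Sph^{N-1}$.
\item If $A$ and $B$ are continuous real functions of finitely many spins, and if the distance of $x_L\in\T_L$ from the origin tends to infinity, then
\[
\la A\,T_{x_L}B\ra_L\longrightarrow\int_{\Sph^{N-1}}\mu^v(A)\,\mu^v(B)\dd v .
\]
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}[(i)]
\item The condition $N\leq4$ is needed because we apply Ginibre's inequality to both blocks of the spin. We obtain no classification for $N\geq5$, and none for Gibbs measures which are not periodic.
\item The proof of Theorem \ref{thm:phases} uses only the folding of two copies. Reflections of the lattice enter in the proof of Theorem \ref{thm:torus}.
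\end{enumerate}
\end{rem}

\section{Applications}\label{sec:applications}

Throughout this section $N\in\{2,3,4\}$. We write $\bar\mu_\beta=\int\mu^v\dd v$ for the uniform mixture of the pure phases.

\subsection{The thermodynamic limit}

Let $p(\beta,h)$ be the pressure, that is, the limit of $L^{-d}$ times the logarithm of the partition function on $\T_L$ when the term $h\sum_xS_x^1$ is added to the exponent. The next result uses only Theorem \ref{thm:phases}. Its second part excludes a latent heat at every temperature.

\begin{thm}\label{thm:thermo}
Let $d\geq2$.
\begin{enumerate}[(i)]
\item For every $\beta>0$ the torus measures converge locally to $\bar\mu_\beta$, and $\bar\mu_\beta$ is weakly continuous in $\beta$.
\item The function $\beta\mapsto p(\beta,0)$ is continuously differentiable on $(0,\infty)$.
\item The number $m^*$ is the spontaneous magnetisation $\lim_{h\downarrow0}h^{-1}(p(\beta,h)-p(\beta,0))$.
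\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{thm:phases}, averaging any element of $\Gcal_\beta$ over $O(N)$ gives $\bar\mu_\beta$. Thus $\bar\mu_\beta$ is the only $O(N)$-invariant element of $\Gcal_\beta$. Every limit point of the torus measures, or of $\bar\mu_{\beta'}$ as $\beta'\to\beta$, is such an element, and (i) follows by compactness.

The derivative in $\beta$ of the torus pressure at $h=0$ is $d\,\la S_0\cdot S_{e_1}\ra_L$. It converges boundedly to $d\,\bar\mu_\beta(S_0\cdot S_{e_1})$, which is continuous in $\beta$. Integration gives (ii). Finally, the right derivative of the pressure at $h=0$ is the maximum of $\nu(S_0^1)$ over $\nu\in\Gcal_\beta$ \cite[Chapter 16]{Geo}, and this maximum is $m^*$.
\end{proof}

\subsection{Long-range order and random loops}

The matrix $\mu^v(S_0\otimes S_0)$ has trace one and commutes with the stabiliser of $v$ in $O(N)$. It is therefore equal to $q\,v\otimes v+\frac{1-q}{N}I$ for a number $q=q(\beta)$.

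\begin{thm}\label{thm:lro}
Let $d\geq3$, $\beta>0$, and let $x_L$ be as in Theorem \ref{thm:torus}. Then
\[
\la S_0\cdot S_{x_L}\ra_L\longrightarrow(m^*)^2,\qquad
\la S_0^1S_0^2\,S_{x_L}^1S_{x_L}^2\ra_L\longrightarrow\frac{q^2}{N(N+2)} .
\]
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:torus}(ii) with $A=B=S_0^i$ and sum over $i$. Then apply it with $A=B=S_0^1S_0^2$, using $\mu^v(A)=qv_1v_2$ and $\int v_1^2v_2^2\dd v=1/(N(N+2))$.
\end{proof}

In the loop representation of the model, the second correlation describes the event that one loop visits both vertices \cite{BU}. Its site-monotonicity was proved in \cite{LT2}. The factor $1/(N+2)$ in its limit agrees with the Poisson--Dirichlet conjecture of \cite{BU}, which we do not prove.

\section{Proof of Theorem \ref{thm:phases}}\label{sec:proofphases}

Fix $a\in\{1,2\}$ with $b:=N-a\geq1$, and split each spin as
\[
S_x=(\rho_x\sigma_x,\bar\rho_x\tau_x),\qquad \rho_x\in[0,1],\quad\bar\rho_x=\sqrt{1-\rho_x^2},\quad\sigma_x\in\Sph^{a-1},\quad\tau_x\in\Sph^{b-1}.
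\]
If $S_x$ is uniform, then $\rho_x,\sigma_x,\tau_x$ are independent, $\sigma_x$ and $\tau_x$ are uniform, and $\rho_x$ has density proportional to $\rho^{a-1}(1-\rho^2)^{b/2-1}$. Let $t_x$ be the image of $\rho_x$ under the corresponding distribution function. The reference law of $t_x$ is then Lebesgue measure on $[0,1]$. Moreover, $\rho_x$ is an increasing continuous function of $t_x$, which is smooth and has positive derivative on $(0,1)$. Under any Gibbs measure $0<t_x<1$ almost surely. We have
\[
\beta S_x\cdot S_y=J_{xy}\,\sigma_x\cdot\sigma_y+K_{xy}\,\tau_x\cdot\tau_y,\qquad J_{xy}=\beta\rho_x\rho_y,\quad K_{xy}=\beta\bar\rho_x\bar\rho_y .
\]
The couplings $J=J(t)$ increase with the field $t$ and the couplings $K=K(t)$ decrease.

Let $P_\nu$ be the law of $t$ under $\nu$. We write $P\preceq P'$ if $P$ and $P'$ can be coupled so that $t_x\leq t'_x$ for all $x$. This relation is preserved by weak limits. The following lemma is the main step.

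\begin{lem}\label{lem:order}
Suppose that $a,b\in\{1,2\}$. For any two pure phases $\nu$ and $\nu'$ we have $P_\nu\preceq P_{\nu'}$ or $P_{\nu'}\preceq P_\nu$.
\end{lem}

Before proving it we collect some facts about the model of one block.

\subsection{Spins with one or two components}\label{sec:ginibre}

Identify $\Sph^{a-1}$ with the group $\G$, which is $\{\pm1\}$ if $a=1$ and the complex unit circle if $a=2$. For a finitely supported $n:\Z^d\to\Z$ put
\[
\sigma^n=\prod_x\sigma_x^{n_x},\qquad c_n=\re\sigma^n,\qquad[n]=\sum_xn_x .
\]
For an edge $e=\{x,y\}$ put $c_e=\sigma_x\cdot\sigma_y=c_{\delta_x-\delta_y}$. Given couplings $J_e\geq0$, consider the model with weight $\exp(\sum_eJ_ec_e)$. We denote its partition function in $\Lambda$ with free boundary condition by $Z^a_\Lambda(J)$, and its expectation with boundary condition $\eta$ by $\la\cdot\ra^\eta_{\Lambda,J}$. The symbol $+$ stands for $\eta\equiv1$.

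Let $\sigma'$ be a second copy of the spins. Ginibre's inequality \cite{Gin}, in the form given in \cite{MMP}, states that
\begin{equation}\label{eq:ginibre}
\int\prod_{i=1}^k\Big(\re\sigma^{n_i}\pm\re\big(g_i\,\sigma'^{\,n_i}\big)\Big)\dd\sigma\dd\sigma'\geq0
\end{equation}
for any $n_i$, any $g_i\in\G$ and any choice of signs. For $a=1$, substitute $\sigma'=\sigma\zeta$; each factor becomes the character $\sigma^{n_i}$ times the non-negative function $1\pm g_i\zeta^{n_i}$. For $a=2$, substitute $\sigma=e^{\mathrm i(\alpha-\alpha')}$, $\sigma'=e^{\mathrm i(\alpha+\alpha')}$ and $g_i=e^{-\mathrm i\psi_i}$. Each factor becomes $2F_i(\alpha)F_i(\alpha')$, where $F_i(\alpha)$ is the cosine or the sine of $n_i\cdot\alpha-\psi_i/2$, so the integral is a square. In this case \eqref{eq:ginibre} is reflection positivity for the exchange of $\alpha$ and $\alpha'$.

By expanding the exponentials, \eqref{eq:ginibre} remains true when the two copies are weighted by the model, either both with free boundary condition, or $\sigma$ with the $+$ and $\sigma'$ with an arbitrary boundary condition. This has two standard consequences.
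\begin{enumerate}
\item[(G1)] With free or $+$ boundary condition, $\la c_n\ra\geq0$ and $\Cov(c_n,c_{n'})\geq0$. In particular $\la c_n\ra$ is non-decreasing in the couplings.
\item[(G2)] If $n$ is supported in $\Lambda$, then $|\la\sigma^n\ra^\eta_{\Lambda,J}|\leq\la\sigma^n\ra^+_{\Lambda,J}$ for every $\eta$.
\end{enumerate}
By (G2), the numbers $\la\sigma^n\ra^+_{\Lambda,J}$ decrease as $\Lambda$ grows. They define a Gibbs measure $\la\cdot\ra^+_J$, which is covariant under translations of $J$, and every Gibbs measure $\kappa$ with couplings $J$ satisfies
\begin{equation}\label{eq:maximal}
|\kappa(\sigma^n)|\leq\la\sigma^n\ra^+_J .
\end{equation}
A boundary point of a disc is an extreme point of that disc, so \eqref{eq:maximal} shows that $\la\cdot\ra^+_J$ is an extremal Gibbs measure. Let $\la\cdot\ra^u_J$ be its image under multiplication of all spins by $u\in\G$, so that $\la\sigma^n\ra^u_J=u^{[n]}\la\sigma^n\ra_J^+$.

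\begin{lem}\label{lem:mmp}
Suppose that $J_e>0$ for every edge $e$.
\begin{enumerate}[(i)]
\item If a Gibbs measure $\kappa$ satisfies $\kappa(c_e)=\la c_e\ra^+_J$ for every $e$, then $\kappa$ is a mixture of the measures $\la\cdot\ra^u_J$, $u\in\G$.
\item If $a=1$ and $\la\sigma_0\ra^+_J=0$, then $\la\cdot\ra^+_J$ is invariant under $\sigma\mapsto-\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\kappa$ be as in (i), and let $\mathcal N$ be the set of $n$ with $\kappa(c_n)=\la c_n\ra^+_J$. By \eqref{eq:maximal}, $\kappa(\sigma^n)=\la\sigma^n\ra_J^+$ for $n\in\mathcal N$. Take $n\in\mathcal N$ and an edge $e=\{x,y\}$. Sample $\sigma$ from $\la\cdot\ra_J^+$ and, independently, $\sigma'$ from $\kappa$. For $|s|\leq J_e$,
\[
\E\Big[(c_n-c_n')\,e^{s(c_e+c_e')}\Big]\geq0 .
\]
Indeed, in finite volume this is \eqref{eq:ginibre} with $J_e$ replaced by $J_e+s\geq0$; we then average over the boundary condition of $\sigma'$ and let the volume grow. The left side vanishes at $s=0$, hence so does its derivative. Since $\kappa$ and $\la\cdot\ra^+_J$ agree on $c_n$ and on $c_e$, this gives $\la c_nc_e\ra^+_J=\kappa(c_nc_e)$. Now $2c_nc_e=c_{n+\delta_x-\delta_y}+c_{n-\delta_x+\delta_y}$, so \eqref{eq:maximal} implies that $n\pm(\delta_x-\delta_y)\in\mathcal N$. It follows that membership of $n$ in $\mathcal N$ depends only on $[n]$.

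As $0\in\mathcal N$, the measures $\kappa$ and $\la\cdot\ra_J^+$ agree on all $\G$-invariant characters, and so their averages over $\G$ coincide. The decomposition of a Gibbs measure into extremal ones is unique \cite[Chapter 7]{Geo}. The decomposition of the average of $\kappa$ is thus carried by the orbit of $\la\cdot\ra_J^+$, and the same must hold for $\kappa$. This proves (i). For (ii), let $\kappa$ be the image of $\la\cdot\ra^+_J$ under $\sigma\mapsto-\sigma$. Then $\mathcal N$ contains $0$ and $\delta_0$, and every character of the Ising spins is $\sigma^n$ for some $n$ with $[n]\in\{0,1\}$.
\end{proof}

We also need a strict version of (G1). Let $\gamma$ be a simple cycle of length $\ell$ in $\Lambda$, let $e\neq f$ be edges of $\gamma$, and suppose that all couplings are at most $\beta$. Then, with free boundary condition,
\begin{equation}\label{eq:strict}
\Cov(c_e,c_f)\geq a^{1-\ell}e^{-4d\beta\ell}\prod_{g\in\gamma\setminus\{e,f\}}J_g .
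\end{equation}
To see this, write
\[
2Z^a_\Lambda(J)^2\Cov(c_e,c_f)=\int(c_e-c_e')(c_f-c_f')\prod_ge^{J_g(c_g+c_g')}\dd\sigma\dd\sigma'
\]
and expand the exponentials of the edges which touch $\gamma$. All terms are non-negative by \eqref{eq:ginibre}. Keep the one in which each $g\in\gamma\setminus\{e,f\}$ occurs to first order and all other expanded edges to order zero. The product of $c_g$ over a proper non-empty subset of $\gamma$ has integral $0$, and the product over all of $\gamma$ has integral $a^{1-\ell}$. Our term therefore equals $2a^{1-\ell}Z_0^2\prod_{g\in\gamma\setminus\{e,f\}}J_g$, where $Z_0$ is the partition function without the edges touching $\gamma$. Since $Z_\Lambda^a(J)\leq e^{2d\beta\ell}Z_0$, we obtain \eqref{eq:strict}.

\subsection{Folding two pure phases}

Let $\Lambda$ be a box and define, for $t\in[0,1]^\Lambda$,
\[
W(t)=\log Z^a_\Lambda(J(t))+\log Z_\Lambda^b(K(t)).
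\]
In the O($N$) model on $\Lambda$ with free boundary condition, the field $t$ has a density $q_\Lambda$ proportional to $e^W$. Under a Gibbs measure $\nu$, its restriction to $\Lambda$ has a continuous density $p_\Lambda$. The boundary edges contribute at most $\beta|\partial\Lambda|$ to the exponent in absolute value, so
\begin{equation}\label{eq:boundary}
|\log p_\Lambda-\log q_\Lambda|\leq2\beta|\partial\Lambda| .
\end{equation}

Enumerate the vertices of $\Lambda$. Call a continuous map $\Phi:[0,1]^\Lambda\to[0,1]^\Lambda$ \emph{triangular} if each $\Phi_i$ depends only on $t_1,\dots,t_i$ and is an increasing bi-Lipschitz bijection of $[0,1]$ as a function of $t_i$, with uniform constants. Put $\Jac\Phi=\prod_i\partial_i\Phi_i$. Changing variables one at a time, starting with the last, gives $\int q_\Lambda(\Phi(t))\Jac\Phi(t)\dd t=1$. By Jensen's inequality, the logarithm of $q_\Lambda(\Phi)\Jac\Phi/p_\Lambda$ has non-positive expectation under $\nu$. Together with \eqref{eq:boundary} this yields
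\begin{equation}\label{eq:transport}
\nu\big[W(\Phi(t))-W(t)+\log\Jac\Phi(t)\big]\leq2\beta|\partial\Lambda|
\end{equation}
for every triangular map $\Phi$.

\begin{proof}[Proof of Lemma \ref{lem:order}]
Write $t\vee t'$ and $t\wedge t'$ for the coordinate-wise maximum and minimum, and let
\[
\Delta(t,t')=W(t\vee t')+W(t\wedge t')-W(t)-W(t')
\]
be the gain in weight produced by folding. We show that $\Delta$ is at most of boundary order under a suitable coupling, and that it counts the pairs of vertices at which $t$ and $t'$ are ordered in opposite ways.

\emph{Upper bound.} Let $p_\Lambda$ and $p'_\Lambda$ be the densities associated with $\nu$ and $\nu'$, and let $\Psi$ be the Knothe--Rosenblatt map between them. That is, $\Psi_i(t_1,\dots,t_{i-1},\cdot)$ is the increasing map which sends the conditional law under $p_\Lambda$ of the $i$-th coordinate, given $t_1,\dots,t_{i-1}$, to its conditional law under $p_\Lambda'$, given $\Psi_1,\dots,\Psi_{i-1}$. The densities are continuous and positive on the closed cube, so $\Psi$ is triangular. If $t$ has density $p_\Lambda$, then $t'=\Psi(t)$ has density $p'_\Lambda$, and $\Jac\Psi(t)=p_\Lambda(t)/p_\Lambda'(t')$. By \eqref{eq:boundary},
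\begin{equation}\label{eq:jacobian}
\log\Jac\Psi(t)\geq W(t)-W(t')-4\beta|\partial\Lambda| .
\end{equation}
The maps $\Phi^+(t)=t\vee\Psi(t)$ and $\Phi^-(t)=t\wedge\Psi(t)$ are triangular as well. Where $\Psi_i\neq t_i$, one of $\partial_i\Phi^+_i$ and $\partial_i\Phi_i^-$ equals $1$ and the other equals $\partial_i\Psi_i$. Almost everywhere on $\{\Psi_i=t_i\}$, all three derivatives equal $1$. Hence $\Jac\Phi^+\Jac\Phi^-=\Jac\Psi$ almost everywhere. Adding \eqref{eq:transport} for $\Phi^+$ and $\Phi^-$ and using \eqref{eq:jacobian}, we obtain
\begin{equation}\label{eq:upper}
\nu\big[\Delta(t,\Psi(t))\big]\leq8\beta|\partial\Lambda| .
\end{equation}

\emph{Lower bound.} Regard $U=\log Z_\Lambda^a(J)$ as a function of $\rho\in[0,1]^\Lambda$. For $x\neq y$,
\begin{equation}\label{eq:mixed}
\frac{\partial^2U}{\partial\rho_x\partial\rho_y}=\beta\,\mathbf 1_{x\sim y}\la c_{\{x,y\}}\ra+\beta^2\sum_{x'\sim x}\sum_{y'\sim y}\rho_{x'}\rho_{y'}\Cov\big(c_{\{x,x'\}},c_{\{y,y'\}}\big),
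\end{equation}
and every term is non-negative by (G1). The vectors $\delta=(\rho-\rho')_+$ and $\delta'=(\rho'-\rho)_+$ have disjoint supports, and the contribution of $U$ to $\Delta$ is
\begin{equation}\label{eq:double}
\int_0^1\!\!\int_0^1\sum_{x\neq y}\delta_x\,\delta_y'\,\frac{\partial^2U}{\partial\rho_x\partial\rho_y}\big(\rho\wedge\rho'+s\delta+s'\delta'\big)\dd s\dd s'\geq0 .
\end{equation}
Since $b\leq2$, the same computation in the variables $\bar\rho$ shows that the contribution of $\log Z^b_\Lambda(K)$ is non-negative. Passing from $\rho$ to $\bar\rho$ only exchanges the maximum and the minimum.

Now fix distinct $x,y\in\Z^d$. Since $d\geq2$, there is a simple cycle $\gamma$ through $x$ and $y$. Choose distinct edges $e\ni x$ and $f\ni y$ of $\gamma$. If $\gamma\subset\Lambda$, then by \eqref{eq:strict} the derivative \eqref{eq:mixed} is at least $c\prod_{w\in\gamma}\rho_w^2$, where the product is over the vertices of $\gamma$ and $c>0$ depends only on $\gamma$, $d$ and $\beta$. Define
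\[
H(t,t')=(\rho_x-\rho_x')_+\,(\rho_y'-\rho_y)_+\prod_{w\in\gamma}(\rho_w\wedge\rho_w')^2 .
\]
Keeping in \eqref{eq:double} only the translates of the pair $(x,y)$, we find
\begin{equation}\label{eq:lower}
\Delta(t,t')\geq c\sum_{z:\ \gamma+z\subset\Lambda}T_zH(t,t') .
\end{equation}

\emph{Conclusion.} Take $\Lambda=\Lambda_r$, translate the pair $(t,\Psi(t))$ so that a uniformly chosen vertex of $\Lambda_r$ is at the origin, and let $Q$ be a weak limit point as $r\to\infty$. Then $Q$ is a translation invariant coupling of $P_\nu$ and $P_{\nu'}$. By \eqref{eq:upper} and \eqref{eq:lower}, $Q(H)=0$ for every choice of $x\neq y$. All $\rho_w$ and $\rho_w'$ are almost surely positive. Therefore, $Q$-almost surely, either $t\geq t'$ everywhere or $t\leq t'$ everywhere.

Both events are translation invariant, and at least one has positive probability. Condition $Q$ on it. The new marginals are translation invariant and absolutely continuous with respect to the ergodic measures $P_\nu$ and $P_{\nu'}$, so they are still $P_\nu$ and $P_{\nu'}$. This is the required coupling.
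\end{proof}

\subsection{Recovering a pure phase from the lengths}

The next lemma allows any $b\geq1$.

\begin{lem}\label{lem:conditional}
For every pure phase $\nu$ there is a non-random $u\in\G$ such that the conditional law of $\sigma$ given $(t,\tau)$ is almost surely $\la\cdot\ra^u_{J(t)}$.
\end{lem}

\begin{proof}
Let $\kappa$ denote this conditional law. It is almost surely a Gibbs measure with the positive couplings $J=J(t)$. We first check the hypothesis of Lemma \ref{lem:mmp}(i).

Take a smooth function $\xi\geq0$ with compact support in $(0,1)$. For small $|\eps|$ the map $\Phi^\eps(t)=(t_x+\eps\xi(t_x))_x$ is triangular. Let $\dot J_e\geq0$ be the derivative of $J_e(\Phi^\eps t)$ at $\eps=0$. Below, $C$ depends only on $\xi,\beta,d$ and $N$. For every Gibbs measure $\lambda$ with couplings $J(t)$, and for either sign of $\eps$,
\begin{equation}\label{eq:jensen}
\log Z^a_\Lambda(J(\Phi^\eps t))-\log Z_\Lambda^a(J(t))\geq\eps\sum_{e\subset\Lambda}\dot J_e\,\lambda(c_e)-C\eps^2|\Lambda|-2\beta|\partial\Lambda| .
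\end{equation}
Indeed, add to both partition functions the boundary edges, with couplings $J(t)$ and a boundary condition $\eta$. This changes each logarithm by at most $\beta|\partial\Lambda|$. By Jensen's inequality, the new difference is at least $\sum_{e\subset\Lambda}(J_e(\Phi^\eps t)-J_e(t))\la c_e\ra^\eta_{\Lambda,J}$. Averaging over $\eta$ with respect to $\lambda$ gives \eqref{eq:jensen}.

Jensen's inequality with free boundary condition also gives
\[
\log Z^b_\Lambda(K(\Phi^\eps t))+\log Z^b_\Lambda(K(\Phi^{-\eps}t))-2\log Z^b_\Lambda(K(t))\geq-C\eps^2|\Lambda| ,
\]
and clearly $\log\Jac\Phi^\eps+\log\Jac\Phi^{-\eps}\geq-C\eps^2|\Lambda|$. For $\eps>0$ we now add \eqref{eq:transport} for $\Phi^\eps$ and $\Phi^{-\eps}$. We use \eqref{eq:jensen} with $\lambda=\la\cdot\ra_J^+$ for the first map and with $\lambda=\kappa$ for the second. The result is
\[
\eps\sum_{e\subset\Lambda}\nu\Big[\dot J_e\big(\la c_e\ra^+_J-\kappa(c_e)\big)\Big]\leq C\eps^2|\Lambda|+8\beta|\partial\Lambda| .
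\]
Each integrand is non-negative by \eqref{eq:maximal}, and its expectation depends only on the direction of $e$. Divide by $\eps|\Lambda|$, let $\Lambda\uparrow\Z^d$ and then $\eps\downarrow0$. We find that every integrand vanishes almost surely. Since $\dot J_{xy}>0$ when $\xi(t_x)>0$, a countable family of functions $\xi$ shows that almost surely $\kappa(c_e)=\la c_e\ra_J^+$ for all $e$. By Lemma \ref{lem:mmp}, $\kappa=\int\la\cdot\ra_J^u\,\varpi(\mathrm du)$ for a probability measure $\varpi$, which may depend on $(t,\tau)$.

It remains to remove the mixture. By the ergodic theorem, $\nu$-almost surely and for all $n$,
\[
\frac1{|\Lambda_r|}\sum_{x\in\Lambda_r}T_x\sigma^n\to\nu(\sigma^n),\qquad
\frac1{|\Lambda_r|}\sum_{x\in\Lambda_r}\la T_x\sigma^n\ra_J^+\to\nu\big[\la\sigma^n\ra^+_J\big] .
\]
For almost every $(t,\tau)$ and $\varpi$-almost every $u$, the first limit holds almost surely under $\la\cdot\ra^u_J$. Taking expectations in it and comparing with the second, we get
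\begin{equation}\label{eq:phase}
\nu(\sigma^n)=u^{[n]}\,\nu\big[\la\sigma^n\ra_J^+\big]\qquad\text{for all }n .
\end{equation}
These equations for $u$ are not random. Fix one solution $u_0$ and let $u$ be any other. For each $n$, either $u^{[n]}=u_0^{[n]}$, or the non-negative variable $\la\sigma^n\ra^+_J$ vanishes almost surely. Thus, outside a null set which does not depend on $u$, we have $\la\cdot\ra_J^u=\la\cdot\ra_J^{u_0}$. Hence $\kappa=\la\cdot\ra_J^{u_0}$.
\end{proof}

\subsection{Proof of (i) and (ii)}

Since $N\leq4$, we can choose $a,b\in\{1,2\}$. We apply Lemma \ref{lem:conditional} to both blocks. For every pure phase $\nu$ there are $u\in\Sph^{a-1}$ and $w\in\Sph^{b-1}$ such that
\begin{equation}\label{eq:product}
\nu=P_\nu(\mathrm dt)\otimes\la\cdot\ra^u_{J(t)}\otimes\la\cdot\ra^w_{K(t)} .
\end{equation}
In particular $M(\nu)=\big(m_1(P_\nu)\,u,\ m_2(P_\nu)\,w\big)$, where
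\[
m_1(P)=\int\rho_0\,\la\sigma_0\ra^+_{J(t)}\,P(\mathrm dt),\qquad m_2(P)=\int\bar\rho_0\,\la\tau_0\ra^+_{K(t)}\,P(\mathrm dt).
\]
By (G1), the first integrand is non-decreasing in $t$ and the second is non-increasing. Therefore
\begin{equation}\label{eq:monotone}
P\preceq P'\quad\Longrightarrow\quad m_1(P)\leq m_1(P')\ \text{ and }\ m_2(P)\geq m_2(P') .
\end{equation}
Fix a unit vector $v=(v_1,v_2)\in\R^a\times\R^b$ with $v_1\neq0$ and $v_2\neq0$.

Let $\nu$ and $\nu'$ be pure phases. After rotating each of them, we may assume that $M(\nu)=mv$ and $M(\nu')=m'v$ with $m,m'\geq0$. By Lemma \ref{lem:order} we may also assume that $P_\nu\preceq P_{\nu'}$. Then \eqref{eq:monotone} reads $m|v_1|\leq m'|v_1|$ and $m|v_2|\geq m'|v_2|$. Hence $m=m'$, which proves (i).

In (ii), existence follows by rotating any pure phase. By rotation invariance it suffices to prove uniqueness for our fixed $v$. So let $\nu$ and $\nu'$ be pure phases with magnetisation $m^*v$.

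Suppose first that $m^*>0$. For small $\eps>0$, let $R_\eps$ be the rotation by the angle $\eps$ in the plane spanned by $(v_1,0)$ and $(0,v_2)$ which increases the length of the first block of $v$. Then $m_1(P_{R_\eps\nu'})>m_1(P_\nu)$, so \eqref{eq:monotone} rules out $P_{R_\eps\nu'}\preceq P_\nu$. Lemma \ref{lem:order} gives $P_\nu\preceq P_{R_\eps\nu'}$, and letting $\eps\downarrow0$ we obtain $P_\nu\preceq P_{\nu'}$. The reverse relation holds by symmetry, so $P_\nu=P_{\nu'}$. For both phases we must have $u=v_1/|v_1|$ and $w=v_2/|v_2|$ in \eqref{eq:product}. Hence $\nu=\nu'$.

Suppose now that $m^*=0$. We claim that every pure phase is $O(N)$-invariant. For this purpose apply Lemma \ref{lem:conditional} with the splitting $N=1+(N-1)$. Since the first component of the magnetisation vanishes, $\la\sigma_0\ra_J^+=0$ almost surely. By Lemma \ref{lem:mmp}(ii), the phase is invariant under changing the sign of the first component of all spins. The same applies to each of its rotations. It is thus invariant under all reflections, and these generate $O(N)$.

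Returning to the splitting $N=a+b$, we deduce that $\nu(\rho_x^2)=a/N=\nu'(\rho_x^2)$ for all $x$. The monotone coupling from Lemma \ref{lem:order} must then satisfy $t=t'$, so $P_\nu=P_{\nu'}$. By invariance under $O(a)\times O(b)$, we may take $u=w=1$ in \eqref{eq:product} for both phases. Again $\nu=\nu'$, and (ii) is proved.

\subsection{Proof of (iii)}

We first find a pure phase whose field $t$ has a trivial tail. Let $P^+_\Lambda$ be the law of $t$ under $\mu_\Lambda^\eta$, where $\eta$ is the configuration with $\rho\equiv1$ and $\sigma\equiv1$. Its density is proportional to the product of the partition function of $\sigma$ with $+$ boundary condition and that of $\tau$ with free boundary condition. As in \eqref{eq:mixed} and \eqref{eq:double}, this density $p$ satisfies $p(t\vee t')p(t\wedge t')\geq p(t)p(t')$. It follows that increasing functions are non-negatively correlated, also after conditioning on some of the coordinates \cite{KR}.

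Let $\Lambda\subset\Lambda'$ and $x\in\Lambda$. For each edge $e$ at $x$, (G1) and (G2) show that $\la c_e\ra$ is at least as large in the $\sigma$-model of $P_\Lambda^+$ as in that of $P^+_{\Lambda'}$. The same is true of the value of $\rho$ at the other end of $e$. Thus the derivative in $\rho_x$ of the logarithm of the $\sigma$-partition function is at least as large for $\Lambda$ as for $\Lambda'$. By (G1), the derivative in $\bar\rho_x$ of the logarithm of the $\tau$-partition function is at most as large for $\Lambda$ as for $\Lambda'$. Consequently $P_\Lambda^+$ has an increasing density with respect to $P^+_{\Lambda'}(\,\cdot\mid t_{\Lambda'\setminus\Lambda})$. For every increasing continuous function $F$ of $t_\Lambda$ this gives
\begin{equation}\label{eq:domination}
P^+_{\Lambda'}(F\mid t_{\Lambda'\setminus\Lambda})\leq P_\Lambda^+(F).
\end{equation}
The measures $P^+_\Lambda$ therefore decrease to a limit $P^+$. This limit does not depend on the exhausting sequence, so it is translation invariant. Letting $\Lambda'\uparrow\Z^d$ and then $\Lambda\uparrow\Z^d$ in \eqref{eq:domination}, we see that the conditional expectation of $F$ under $P^+$, given the tail, is at most $P^+(F)$. It must then equal $P^+(F)$. Such functions $F$ span a dense subspace, so $P^+$ has a trivial tail and is mixing.

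A limit point of $\mu_\Lambda^\eta$ is a Gibbs measure under which $t$ has law $P^+$. Averaging it over translations and passing to a limit, we obtain an element of $\Gcal_\beta$ with the same property. It is a mixture of pure phases and $P^+$ is ergodic, so $P_\nu=P^+$ for some pure phase $\nu$.

We now show that this $\nu$ is mixing. Let $A$ and $B$ be bounded local functions, each a product of a function of $t$, a function of $\sigma$ and a function of $\tau$. The two conditional measures in \eqref{eq:product} are extremal Gibbs measures, and hence have trivial tails \cite[Chapter 7]{Geo}. Therefore
\[
\nu(A\,T_xB\mid t)-\nu(A\mid t)\,\nu(T_xB\mid t)\longrightarrow0\qquad\text{almost surely, as }|x|\to\infty .
\]
We have $\nu(T_xB\mid t)=T_x\nu(B\mid t)$ and $P^+$ is mixing. Taking expectations gives $\nu(A\,T_xB)\to\nu(A)\nu(B)$, and by density $\nu$ is mixing. Every $\mu^v$ is a rotation of $\nu$, so it is mixing too.

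Finally, let $\lambda$ be a Gibbs measure which is invariant under a subgroup $\Gamma\subset\Z^d$ of finite index. The average of its finitely many translates belongs to $\Gcal_\beta$, and so equals $\int\mu^v\,\pi_0(\mathrm dv)$ for some $\pi_0$. The measure $\lambda$ has a $\Gamma$-invariant density with respect to this average. Each $\mu^v$ is mixing and hence ergodic under $\Gamma$, so this density is $\mu^v$-almost surely equal to a constant $\varphi(v)$. Thus $\lambda=\int\mu^v\,\varphi(v)\,\pi_0(\mathrm dv)$. This completes the proof of Theorem \ref{thm:phases}.\qed

\section{Proof of Theorem \ref{thm:torus}}\label{sec:prooftorus}

Local convergence describes the torus only at bounded distances. To reach all distances we use the site-monotonicity argument of \cite{LT2}, applied to functions of several spins.

\begin{lem}\label{lem:site}
Let $D$ and $B$ be continuous real functions of finitely many spins, and suppose that the distance of $x_L\in\T_L$ from the origin tends to infinity. Then
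\[
\limsup_{L\to\infty}\,\la D\,T_{x_L}B\ra_L^2\leq\|B\|_\infty^2\int\mu^v(D)^2\dd v .
\]
\end{lem}

\begin{proof}
Let $D$ and $B$ depend only on the spins in $\Lambda_r$. Fix a coordinate $j$ and put $G(n)=\la D\,\vartheta_nD\ra_L$. If $2r\leq n\leq L-2r$ and $x_j=n$, then $\Lambda_r$ and $\Lambda_r+x$ lie in opposite halves for $\vartheta_n$. By \eqref{eq:RP}, $G(n)\geq0$ and
\begin{equation}\label{eq:axis}
\la D\,T_xB\ra_L^2\leq\|B\|^2_\infty\,G(n).
\end{equation}
For $2r<n<L-2r$, apply \eqref{eq:RP} with the reflection $\vartheta_{n+1}$ to the functions $D$ and $T_{e_j}D$. Since $\vartheta_{n+1}T_{e_j}D=\vartheta_nD$, we obtain
\[
G(n)\leq\sqrt{G(n-1)\,G(n+1)}\leq\tfrac12\big(G(n-1)+G(n+1)\big).
\]
Thus $G$ is convex on $[2r,L-2r]$. It also has period $L$, so for $R\geq2r$,
\begin{equation}\label{eq:endpoints}
G(n)\leq\max\{G(R),G(-R)\}\qquad\text{whenever }R\leq n\leq L-R .
\end{equation}
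For large $L$, some coordinate of $x_L$ lies in $[R,L-R]$, and \eqref{eq:axis} and \eqref{eq:endpoints} apply to it. By Theorem \ref{thm:thermo}(i), $G(\pm R)$ converges to $\int\mu^v(D\,\vartheta_{\pm R}D)\dd v$ as $L\to\infty$. Each $\mu^v$ is mixing and, by the uniqueness in Theorem \ref{thm:phases}(ii), invariant under lattice reflections. Hence this integral tends to $\int\mu^v(D)^2\dd v$ as $R\to\infty$, for each of the $d$ coordinates.
\end{proof}

Let $Y_r$ be the average of the spins in $\Lambda_r$ and let $Y$ be their average over the whole torus. Put $\chi_r(k)=|\Lambda_r|^{-1}\sum_{x\in\Lambda_r}e^{\mathrm ik\cdot x}$. Since $d\geq3$, the function $1/\omega$ is integrable, and \eqref{eq:IR} gives
\begin{equation}\label{eq:rigid}
\limsup_{L\to\infty}\,\la|Y_r-Y|^2\ra_L\leq\frac N\beta\int_{[-\pi,\pi]^d}\frac{|\chi_r(k)|^2}{\omega(k)}\frac{\mathrm dk}{(2\pi)^d}.
\end{equation}
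The right side tends to $0$ as $r\to\infty$, by dominated convergence. For fixed $r$, the law of $Y_r$ converges to its law under $\bar\mu_\beta$. By the ergodic theorem, $Y_r\to m^*v$ almost surely under $\mu^v$, so the latter law converges to that of $m^*V$ as $r\to\infty$. Together with \eqref{eq:rigid}, this proves (i).

We turn to (ii). The maps $v\mapsto\mu^v(A)$ and $v\mapsto\mu^v(B)$ are continuous because $R\mu^v=\mu^{Rv}$, and they are constant if $m^*=0$. We can therefore choose continuous functions $f$ and $g$ on the closed unit ball of $\R^N$ such that $f(m^*v)=\mu^v(A)$ and $g(m^*v)=\mu^v(B)$ for all $v$. Set $D_r=A-f(Y_r)$ and $D_r'=B-g(Y_r)$. By translation invariance,
\[
\la A\,T_{x_L}B\ra_L=\la D_r\,T_{x_L}B\ra_L+\la D_r'\,T_{-x_L}f(Y_r)\ra_L+\la f(Y_r)\,T_{x_L}g(Y_r)\ra_L .
\]
We let $L\to\infty$ and then $r\to\infty$. By the ergodic theorem, $\mu^v(D_r)$ and $\mu^v(D_r')$ tend to $0$ boundedly, so the first two terms vanish by Lemma \ref{lem:site}. In the third term, \eqref{eq:rigid} and the uniform continuity of $f$ and $g$ allow us to replace both $Y_r$ and $T_{x_L}Y_r$ by $Y$. By (i),
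\[
\la f(Y)g(Y)\ra_L\longrightarrow\int f(m^*v)\,g(m^*v)\dd v=\int\mu^v(A)\,\mu^v(B)\dd v .
\]
This completes the proof of Theorem \ref{thm:torus}.\qed

\end{document}
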